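\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\Fl}{\mathscr{F}\!\ell}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\conv}{Conv}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{setup}{Setup}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
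\newtheorem{case}{Case}
\newtheorem*{notation}{Notation}

\title{Stable irrationality of hypersurfaces in Grassmannians\\
and monomial degenerations of partial flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We study the rationality problem for very general hypersurfaces in
Grassmannians and partial flag varieties. We show that such a hypersurface
of degree $d$ in $\Gr(k,n)$, where $k\le n-k$ and $k(n-k)\ge3$, is not
stably rational when $k(d-1)\ge 3$, with finitely many possible exceptions,
all of them quadric sections. In particular, the degree does not have to
grow with the dimension. Our proofs replace Pl\"ucker forms by their
initial monomials and then fold the resulting lattice points along a
sequence of segments. This gives a combinatorial criterion for a linear
system to degenerate to a quadric bundle with a non-trivial zero-cycle.
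We also apply the criterion to partial flag varieties in all multidegrees,
and to very ample line bundles that separate $4$-jets.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\noindent{\bf Background and motivation.}
A complex variety $X$ is \emph{stably rational} if $X\times\PP^a$ is
birational to a projective space for some $a$. In this paper, we ask when
this happens for a hypersurface in the Grassmannian $\Gr(k,n)$ of
$k$-planes in $\CC^n$. More generally, we consider the variety $\Fl(K;n)$
of flags whose dimensions form a set $K\subseteq\{1,\dots,n-1\}$. A
hypersurface of multidegree $(d_k)_{k\in K}$ in $\Fl(K;n)$ is cut out by a
form of degree $d_k$ in the Pl\"ucker coordinates of the $k$-plane, for
each $k\in K$. A smooth hypersurface of degree $d<n$ in $\Gr(k,n)$ is a
Fano variety, so differential forms do not obstruct its rationality.

\medskip

The case $k=1$ has the longest history. Koll\'ar \cite{Kollar} proved that
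very general hypersurfaces of dimension $N$ and degree at least about
$2N/3$ are irrational. The degeneration method of Voisin \cite{Voisin} and
of Colliot-Th\'el\`ene and Pirutka \cite{CTP} obstructs stable rationality,
and Totaro \cite{Totaro} applied it in a similar range. Schreieder
\cite{Schreieder} lowered the bound to $d\ge\log_2N+2$. Nicaise and Ottem
\cite{NO} brought in subdivisions of lattice polytopes and settled quartic
fivefolds. Moe \cite{Moe} and Lange and Schreieder \cite{LS} then reached
the range $N\le(d+1)2^{d-4}$, $d\ge 4$.

\medskip

For other Grassmannians, Yoshino \cite{Yoshino} transferred stable
irrationality from hypersurfaces in $\PP^{2n-5}$ to hypersurfaces of the
same degree in $\Gr(2,n)$. The closest earlier work that we know is that
of Lange and Zhang \cite{LZ}. They treat all Grassmannians, under a lower
bound on the degree which is again logarithmic in the dimension. For a
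fixed degree, each of these results applies in only finitely many
dimensions. Two questions remain: does the degree really have to grow? And
what happens for quadric and cubic sections?

\medskip

\noindent{\bf Our contribution.}
We show that the degree does not have to grow. Following \cite{CL}, we say
that a smooth projective variety $X$ has \emph{even torsion order} if no
odd integer kills the degree zero part of $\CH_0(X_L)$ for all field
extensions $L$ at once. Such a variety is neither stably rational nor
retract rational \cite[Lemme~1.5]{CTP}.

\begin{theorem}\label{thm: grassmannians}
Let $k\le n-k$ and $k(n-k)\ge3$, and suppose that $k(d-1)\ge3$. If $d=2$,
suppose also that $n-k\ge30$. Then a very general hypersurface of degree
$d$ in $\Gr(k,n)$ has even torsion order. In particular, it is not stably
rational.
\end{theorem}

For partial flag varieties with a step away from both ends, we obtain an
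answer in every ample multidegree once $n$ is large.

\begin{theorem}\label{thm: flags}
Let $n\ge83$ and suppose that $K$ contains an integer $k$ with
$3\le k\le n-3$. Let $X\subset\Fl(K;n)$ be a very general hypersurface
whose degrees are all positive. If one of the degrees equals $1$, then $X$
is rational. Otherwise $X$ has even torsion order, so it is not stably
rational.
\end{theorem}

In degree at least four, we need no information about the ambient variety.

\begin{theorem}\label{thm: jets}
Let $Y$ be a smooth complex projective variety of dimension at least $3$,
and let $\ML$ be a very ample line bundle that separates $4$-jets at some
point. Then a very general member of $|\ML|$ has even torsion order. This
applies to the $d$th power of any very ample line bundle for $d\ge4$, and
so to quartic hypersurfaces in $\PP^D$ for every $D\ge3$.
\end{theorem}

All three theorems follow from one criterion. We attach to a line bundle
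the set $A(\ML)$ of exponents of the monomials that occur as initial forms
of its sections. A \emph{folding} projects this set along a sequence of
segments of lattice length two, where each segment only has to exist after
the earlier projections have been made. Roughly, the folding is
\emph{admissible} if these segments have distinct parities and the final
image has a suitable interior point. See Definitions~\ref{def: exponents}
and~\ref{def: folding}.

\begin{prop}[Folding criterion]\label{prop: criterion}
Let $\ML$ be a very ample line bundle on a smooth complex projective
variety. If $A(\ML)$ has an admissible folding, for some choice of local
coordinates and weights, then a very general member of $|\ML|$ has even
torsion order.
\end{prop}

Two ingredients of the proof come from earlier work. Our special fibers
are toric versions of Schreieder's quadric bundles \cite{Schreieder}, which
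build on the examples of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The
vanishing of a symbol along their boundary is also his idea. The use of
families that are not proper is due to Lange and Schreieder \cite{LS} and
to Lange and Zhang \cite{LZ}. Our contribution is the folding, which
reaches quadric bundles over a torus of arbitrary dimension from equations
of fixed degree. It resembles the classical replacement of a system of real
equations by one sum of squares.

\medskip

\noindent{\bf Structure of the paper.}
In Section~\ref{sec: bundles}, we introduce the quadric bundles and
construct a non-trivial zero-cycle on each of them. See
Lemmas~\ref{lem: pairing} and~\ref{lem: point}. In
Section~\ref{sec: folding}, we define foldings and prove
Proposition~\ref{prop: criterion}. In Section~\ref{sec: applications}, we
give explicit foldings in degrees four, three and two, and deduce the
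theorems. The Grassmannian cases that we do not decide are listed in
Remark~\ref{rmk: remaining}.

\section{Quadric bundles over a torus}\label{sec: bundles}

In this section, we describe the special fibers of our degenerations. We
first recall what we need from Milnor K-theory, for which we refer to
\cite[Chapter~7]{GS}.

\subsection{Symbols and Pfister forms}

\begin{notation}
All fields in this section contain $\CC$. We write
$k_N(L)=K^M_N(L)/2$. Since $-1$ is a square, the ring $k_*(L)$ is
commutative, and $\{a,a\}=\{a,1+a\}=0$ whenever these symbols are defined.
For $x\in(L^*)^N$, we put
\[
\sigma_x=\{x_1,\dots,x_N\}\in k_N(L),\qquad
\Phi_x(u)=\sum_{\varepsilon\in\{0,1\}^N}x^\varepsilon u_\varepsilon^2 .
\]
If $c_0,\dots,c_r\in\ZZ^N$ are distinct modulo $2$, then the diagonal form
$\langle x^{c_0},\dots,x^{c_r}\rangle$ is a subform of $\Phi_x$.
\end{notation}

A discrete valuation $v$ has a residue map $\partial_v$, which factors
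through the completion. It sends $\{h,a_1,\dots,a_N\}$ to
$v(h)\{\bar a_1,\dots,\bar a_N\}$ when the $a_i$ are units. We use the
following two standard theorems.
\begin{itemize}
\item \emph{Weil reciprocity} \cite[Section~7.4]{GS}. If $C$ is a smooth
projective integral curve over $L$ and $\theta\in k_{N+1}(L(C))$, then
$\sum_pN_{L(p)/L}(\partial_p\theta)=0$, where $p$ runs over the closed
points of $C$.
\item \emph{Tsen--Lang} \cite{Lang}. Over a field of transcendence degree
$i$ over an algebraically closed field, every quadratic form in more than
$2^i$ variables is isotropic.
\end{itemize}

The next lemma is due to Elman and Lam \cite{EL}. We include its short proof.

\begin{lemma}\label{lem: pfister}
If $\Phi_x$ is isotropic, then $\sigma_x=0$.
\end{lemma}

\begin{proof}
Let $u\ne0$. We show by induction on $N$ that $\sigma_x=0$ if
$\Phi_x(u)=0$, and that $\sigma_x\cdot\{\Phi_x(u)\}=0$ otherwise. This is
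clear for $N=0$. For $N\ge1$, write $\sigma_x=\sigma'\cdot\{x_N\}$ and
$\Phi_x(u)=b+x_Nb'$, where $b$ and $b'$ are values of the form attached to
$x_1,\dots,x_{N-1}$. We may assume that $\sigma'\ne0$. By induction, $b$
and $b'$ are not both zero, and $\sigma'$ kills the symbol of each one
that is non-zero. If $b=0$ or $b'=0$, the claim follows, using
$\{x_N,x_N\}=0$. Otherwise let $a=x_Nb'/b$, so that
$\sigma_x=\sigma'\cdot\{a\}$ and $\Phi_x(u)=b(1+a)$. If $a=-1$, then
$\sigma_x=0$. If $a\ne-1$, the claim follows from $\{a,1+a\}=0$.
\end{proof}

\subsection{A non-trivial zero-cycle}

Let $\KK=\bigcup_{e\ge1}\CC((s^{1/e}))$ be the field of Puiseux series,
which is algebraically closed.

\begin{setup}\label{setup: bundle}
Fix $N,r\ge1$, vectors $c_0,\dots,c_r,\mu\in\ZZ^N$ and a finite set
$B\subset\ZZ^N$ such that:
\begin{enumerate}
\item[(a)] $c_0,\dots,c_r$ are distinct modulo $2$;
\item[(b)] $\mu$ lies in the interior of $c_0+2\conv(B)$ in $\RR^N$;
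\item[(c)] $\mu\equiv c_j$ modulo $2$ for some $j\ge1$.
\end{enumerate}
Let $G=\sum_{b\in B}x^b$. We define $U\subset\Gm^N\times\BA^r$ to be the
hypersurface over $\KK$ with equation
\begin{equation}\label{eq: f}
f=\sum_{j=1}^rx^{c_j}u_j^2+s\,x^{c_0}G^2-x^\mu=0 .
\end{equation}
\end{setup}

Conditions (a) and (b) make the symbol $\sigma_x$ vanish at infinity on $U$.

\begin{lemma}\label{lem: bounded}
Let $M\supset\KK$ be complete with respect to a discrete valuation $v$ that
is trivial on $\KK$. Let $(x,u)\in U(M)$ and suppose that $\sigma_x\ne0$
in $k_N(M)$. Then $v(x_i)=0$ and $v(u_j)\ge0$ for all $i$ and $j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem: pfister}, the form $\Phi_x$ is anisotropic. By Hensel's
lemma, every diagonal subform of $\Phi_x$ with unit entries has
anisotropic reduction.

Assume by contradiction that $\omega=(v(x_1),\dots,v(x_N))$ is non-zero.
Choose a basis of $\ZZ^N$ whose last $N-1$ members are orthogonal to
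$\omega$, and let $y_1,\dots,y_N$ be the corresponding monomials in $x$.
Then $y_2,\dots,y_N$ are units. The terms of $G(x)$ of least valuation
add up to $y_1^aG_0(y_2,\dots,y_N)$, where $G_0$ is a non-zero Laurent
polynomial over $\KK$. If $G_0(\bar y_2,\dots,\bar y_N)=0$, then $N\ge2$
and $\KK(\bar y_2,\dots,\bar y_N)$ has transcendence degree at most $N-2$
over $\KK$. By the Tsen--Lang theorem, the subform
$\Phi_{(y_2,\dots,y_N)}$ of $\Phi_x$ would then have isotropic reduction,
which is impossible. Therefore
\[
v(G(x))=\min_{b\in B}\langle\omega,b\rangle .
\]
Now (b) gives $v(x^\mu)>v(x^{c_0}G(x)^2)$. Since $s$ is a square in $\KK$,
Hensel's lemma shows that $sx^{c_0}G(x)^2-x^\mu=x^{c_0}u_0^2$ for some
$u_0\in M^*$. Hence $\sum_{j=0}^rx^{c_j}u_j^2=0$. By (a), this contradicts
the anisotropy of $\Phi_x$.

So all $x_i$ are units. Suppose that some $u_j$ has negative valuation, and
take one of least valuation. We divide \eqref{eq: f} by its square and
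reduce. This gives a non-trivial zero of
$\langle\bar x^{c_1},\dots,\bar x^{c_r}\rangle$, which is again a
contradiction.
\end{proof}

We deduce an explicit form of Merkurjev's pairing \cite{Merkurjev} on the
affine scheme $U$.

\begin{lemma}\label{lem: pairing}
For every field $L\supseteq\KK$, the rule
$P\mapsto N_{L(P)/L}(\sigma_{x(P)})$ on closed points defines a
homomorphism $\varphi:\CH_0(U_L)\to k_N(L)$.
\end{lemma}

\begin{proof}
Let $C\subset U_L$ be an integral closed curve and let $h\in L(C)^*$. We
must show that $\varphi(\operatorname{div}h)=0$. Let $\overline C$ be the
smooth projective model of $C$, and consider
$\theta=\{h\}\cdot\sigma_x\in k_{N+1}(L(C))$. A closed point
$p\in\overline C$ lies in the normalization of $C$ exactly when all of
the functions $x_i^{\pm1}$ and $u_j$ are regular at $p$. If so, and if $P$
is its image in $C$, then
\[
N_{L(p)/L}(\partial_p\theta)=\operatorname{ord}_p(h)\,[L(p):L(P)]\,\varphi(P).
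\]
These terms add up to $\varphi(\operatorname{div}h)$. At every other point
$p$, Lemma~\ref{lem: bounded} shows that $\sigma_x$ vanishes over the
completion of $L(C)$, so $\partial_p\theta=0$. The result follows from
Weil reciprocity.
\end{proof}

\begin{lemma}\label{lem: point}
There exist a field $L\supset\KK$ and a point $P\in U(L)$, at which
$df\ne0$, such that no odd multiple of $P$ vanishes in $\CH_0(U_L)$.
\end{lemma}

\begin{proof}
Let $L=\bigcup_{e\ge1}\CC((x_1))\cdots((x_N))((s^{1/e}))$. By (c), we have
$\mu=c_j+2a$ for some $j\ge1$ and $a\in\ZZ^N$. We define $P$ by taking
$x_1,\dots,x_N$ as its torus coordinates, together with
\[
u_j=x^a\left(1-s\,x^{c_0-\mu}G^2\right)^{1/2},\qquad u_i=0\ \text{ for }i\ne j .
\]
The square root is a power series in $s$. We have $f(P)=0$ and
$\partial f/\partial u_j(P)\ne0$.

The field $L$ has the lexicographic valuation $\nu$ with values in
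$\QQ\times\ZZ^N$, which records the exponents of the leading monomial in
$s$ and $x_1,\dots,x_N$. Let $\nu'$ be its component in $\ZZ^N$. For
$b\ne0,1$, either one of $\nu(b)$ and $\nu(1-b)$ is zero, or the two are
equal. Hence
$\{b_1,\dots,b_N\}\mapsto\det(\nu'(b_1),\dots,\nu'(b_N))$ defines a
homomorphism $k_N(L)\to\ZZ/2$. It sends $\varphi(P)=\sigma_x$ to $1$. We
conclude by Lemma~\ref{lem: pairing}.
\end{proof}

\section{Degenerations from foldings}\label{sec: folding}

In this section, we explain how to degenerate a linear system to the
equation \eqref{eq: f}. We begin with the combinatorial data.

\subsection{Initial monomials and foldings}

Let $Y$ be a smooth complex projective variety of dimension $D$. Fix a
point $o\in Y$, local parameters $z_1,\dots,z_D\in\mathcal O_{Y,o}$ and a
weight vector $w\in\ZZ_{>0}^D$. After trivializing a line bundle near $o$,
we may expand its sections as power series in $z$. The \emph{initial form}
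of a section is the sum of its terms of least weight. Up to a scalar, it
does not depend on the trivialization.

\begin{definition}\label{def: exponents}
We write $A(\ML)$ for the set of $a\in\NN^D$ such that $z^a$ is the
initial form of a global section of $\ML$. We often identify $a$ with the
monomial $z^a$.
\end{definition}

Since initial forms are multiplicative, we have the Minkowski sum inclusion
\begin{equation}\label{eq: minkowski}
A(\ML)+A(\ML')\subseteq A(\ML\otimes\ML').
\end{equation}
For Pl\"ucker forms, the choice of initial monomials by a weight is the
idea behind the coherent matching fields of Sturmfels and Zelevinsky
\cite{SZ}. Minkowski sums are used in \cite[Proposition~1]{CMZ} to pass
from the resulting polytopes for Grassmannians to those for partial flag
varieties. We will use \eqref{eq: minkowski} in the same way.

\begin{definition}\label{def: folding}
A \emph{folding} of $A\subset\ZZ^D$ consists of vectors
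$\chi_1,\dots,\chi_r$ that form part of a basis of $\ZZ^D$, where
$1\le r<D$, and of triples $(a_j,a_j',a_j'')\in A^3$ such that
\[
a_j'-a_j\equiv a_j''-a_j'\equiv\chi_j
\pmod{\ZZ\chi_1+\dots+\ZZ\chi_{j-1}}\qquad\text{for }1\le j\le r.
\]
Let $N=D-r$ and let $\pi:\ZZ^D\to\ZZ^N$ be the quotient by all the
$\chi_j$. We put $c_j=\pi(a_j)$ and call its class modulo $2$ the
\emph{parity} of the $j$th triple. The folding is \emph{admissible} if
there are $c_0$, $\mu$ and $B$ for which Setup~\ref{setup: bundle} holds
and
\[
\mu\in\pi(A),\qquad c_0+B+B\subseteq\pi(A).
\]
\end{definition}

\begin{example}\label{ex: bootstrap}
Let $A$ be the set of monomials of degree at most $4$ in
$x_1,x_2,p_1,p_2,q$. Consider the trinomials
\[
f_1=1-2x_1p_1+x_1^2p_1^2,\quad
f_2=x_1x_2^3-2x_2^2q+p_1x_2q^2,\quad
f_3=x_1-2x_1x_2p_2+x_2p_2^2q .
\]
We have $f_1=(x_1p_1-1)^2$. Where $x_1p_1=1$, we have
$f_2=x_1^{-1}x_2(q-x_1x_2)^2$. Where also $q=x_1x_2$, we have
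$f_3=x_1(x_2p_2-1)^2$. So the three supports form a folding with parities
$(0,0)$, $(1,1)$ and $(1,0)$. Notice that $x_1(x_2p_2-1)^2$ has degree
five. It becomes available only because of the earlier relations.
\end{example}

\subsection{Proof of the folding criterion}

We impose the relations of a folding at widely separated scales, so that
each one holds to high order when the next is used. We also need Fulton's
specialization map \cite[Section~20.3]{Fulton}. For a separated scheme of
finite type over a discrete valuation ring, this is a homomorphism from
$\CH_0$ of the generic fiber to $\CH_0$ of the special fiber. It sends the
generic point of a section to its closed point, and it does not require
properness.

\begin{proof}[\bf Proof of Proposition~\ref{prop: criterion}]
Choose an affine neighborhood $Y^\circ$ of $o$ on which $\ML$ is trivial,
such that $z:Y^\circ\to\BA^D$ is \'etale and $z^{-1}(0)=\{o\}$. For each
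$a\in A(\ML)$, choose a section $h_a$ with initial form $z^a$. All of this
data is defined over a countable algebraically closed field
$k_0\subset\CC$. Fix a basis of $H^0(Y,\ML)$ over $k_0$, and let $H$ be
any section whose coordinates are algebraically independent over $k_0$.
Very general sections have this property. By Bertini's theorem, the
hypersurface $\{H=0\}$ is smooth and connected. We show that it has even
torsion order.

\medskip\noindent{\bf Step 1.} We construct an ambient family.
Write $\ZZ^D=\ZZ^N\oplus\bigoplus_j\ZZ\chi_j$, so that
$a=\pi(a)+\sum_j\lambda_j(a)\chi_j$. For $0\le j\le r$, let
$b_j=3^{r-j}$. We define
\[
\xi_j=1+t^{b_j}u_j\quad(1\le j\le r),\qquad
\mathcal A=\Spec\KK[t,x^{\pm1},u,\xi^{-1}],\qquad
[a]=x^{\pi(a)}\prod_{j=1}^r\xi_j^{\lambda_j(a)} .
\]
Consider the map $\mathcal A\to\BA^D$ given by
$z^a\mapsto t^{b_0\langle w,a\rangle}[a]$. Over $\KK(t)$ it is an
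isomorphism onto $\Gm^D$, and it sends the fiber $t=0$ to the origin. Let
$\mathcal Y=\mathcal A\times_{\BA^D}Y^\circ$. This scheme is affine and
smooth over $\KK[t]$. Its generic fiber is an open subset of $Y_{\KK(t)}$,
and its fiber over $t=0$ is $\Gm^N\times\BA^r$.

Put $\hat h_a=t^{-b_0\langle w,a\rangle}h_a$. The functions $z_i$ generate
the ideal of $o$ in $\mathcal O(Y^\circ)$. By Taylor expansion, $h_a-z^a$
therefore lies in the ideal generated by the monomials of weight greater
than $\langle w,a\rangle$. It follows that $\hat h_a$ is regular on
$\mathcal Y$ and that
\[
\hat h_a\equiv[a]\pmod{t^{b_0}},\qquad
\hat h_a\equiv x^{\pi(a)}\pmod t .
\]

\medskip\noindent{\bf Step 2.} We construct the family of hypersurfaces.
Fix $j\ge1$. Since $b_i\ge3b_j$ for $0\le i<j$, the definition of a
folding gives
\[
\hat h_{a_j}-2\hat h_{a_j'}+\hat h_{a_j''}
\equiv[a_j](1-\xi_j)^2=t^{2b_j}[a_j]\,u_j^2\pmod{t^{3b_j}} .
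\]
By admissibility, every exponent of $g=sx^{c_0}G^2-x^\mu$ has the form
$\pi(a)$ with $a\in A(\ML)$. Let $\hat g$ be obtained from $g$ by
replacing each monomial with such an $\hat h_a$. Then
\[
F=\sum_{j=1}^rt^{-2b_j}\bigl(\hat h_{a_j}-2\hat h_{a_j'}+\hat h_{a_j''}\bigr)
+\hat g+tH
\]
is regular on $\mathcal Y$ and reduces to $f$ modulo $t$. Thus its zero
scheme $\mathcal U\subset\mathcal Y$ has special fiber $U$.

We may also view $F$ as a section of $\ML$ over the algebraically closed
field $\Omega=\bigcup_e\KK((t^{1/e}))$. Let $X\subset Y_\Omega$ be its zero
scheme. The coordinates of $F-tH$ lie in $k_0(s,t)$, so the coordinates of
$F$ are algebraically independent over $k_0$. As $\Omega$ and $\CC$ have
the same cardinality, some $k_0$-isomorphism $\Omega\cong\CC$ takes $F$ to
$H$. Hence it suffices to show that $X$ has even torsion order.

\medskip\noindent{\bf Step 3.} We specialize a zero-cycle.
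Assume by contradiction that an odd integer $q$ kills the degree zero part
of $\CH_0(X_{L'})$ for every field $L'\supseteq\Omega$. Take $L$ and $P$
from Lemma~\ref{lem: point}. Since $df(P)\ne0$, Hensel's lemma lifts $P$
to a point $\widetilde P\in\mathcal U(L[[t]])$. Let
$L'=\bigcup_eL((t^{1/e}))$, which contains $\Omega$.

The scheme $\mathcal U_\Omega$ is an affine open subset of $X$, and $X$ is
projective of positive dimension. So there is a point $Q\in X(\Omega)$
outside $\mathcal U_\Omega$. We have $q(\widetilde P-Q)=0$ in
$\CH_0(X_{L'})$, and restriction gives $q\widetilde P=0$ in
$\CH_0(\mathcal U_{L'})$. This rational equivalence is defined over
$L((t^{1/e}))$ for some $e$. We specialize along the ring $L[[t^{1/e}]]$,
whose residue field is $L$, and obtain $qP=0$ in $\CH_0(U_L)$. This
contradicts Lemma~\ref{lem: point}.
\end{proof}

\section{Foldings for Grassmannians and flag varieties}\label{sec: applications}

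In this section, we construct the foldings that prove our theorems. We
write both the triples and the directions $\chi_j$ as monomials.
Throughout, $B$ is the set of images under $\pi$ of the $D$ variables. So
each element of $B+B$ is the image of a monomial of degree two.

\subsection{Quartic sections}

We iterate the construction in Example~\ref{ex: bootstrap}.

\begin{proof}[\bf Proof of Theorem~\ref{thm: jets}]
Take all weights equal to $1$ at a point where $\ML$ separates $4$-jets.
Then $A(\ML)$ contains every monomial of degree at most $4$. Write
$D=3N-3+\delta$ with $N\ge2$ and $\delta\in\{0,1,2\}$. We name the
variables
\[
x_1,\dots,x_N,\qquad p_1,\dots,p_{N-1},\qquad q_2,\dots,q_{N-1},\qquad
y_1,\dots,y_\delta .
\]
We use the triples in the following table. The second and third lines are
taken in turn for $i=2,\dots,N-1$, and each of the last two lines is used
only if its variable $y_1$ or $y_2$ is present.
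\begin{center}
\begin{tabular}{lll}
\toprule
Direction & Triple & Parity\\
\midrule
$x_1p_1$ & $(1,\ x_1p_1,\ x_1^2p_1^2)$ & $0$\\
$q_i/(x_{i-1}x_i)$ & $(x_{i-1}x_i^3,\ x_i^2q_i,\ p_{i-1}x_iq_i^2)$ & $e_{i-1}+e_i$\\
$x_ip_i$ & $(x_{i-1},\ x_{i-1}x_ip_i,\ x_ip_i^2q_i)$ & $e_{i-1}$\\
$y_1$ & $x_{N-1}\cdot(1,\ y_1,\ y_1^2)$ & $e_{N-1}$\\
$y_2$ & $x_{N-1}x_N\cdot(1,\ y_2,\ y_2^2)$ & $e_{N-1}+e_N$\\
\bottomrule
\end{tabular}
\end{center}
All of these monomials have degree at most $4$. The second line is a
geometric progression modulo the earlier relation $x_{i-1}p_{i-1}=1$, and
the third line is one modulo $q_i=x_{i-1}x_i$. The directions, together
with $x_1,\dots,x_N$, form a lattice basis. So we have a folding, with
\[
\pi(x_i)=e_i,\qquad\pi(p_i)=-e_i,\qquad\pi(q_i)=e_{i-1}+e_i,\qquad\pi(y_i)=0 .
\]
Let $c_0=e_N$ and $\mu=2e_N$. The parities in the table are distinct and
differ from $e_N$, and $\mu$ has the parity of the first triple. The
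polytope $\conv(B)$ is a pyramid with apex $e_N$, whose base contains $0$
in its interior in $\RR^{N-1}$. Hence $(\mu-c_0)/2=e_N/2$ is an interior
point of $\conv(B)$. Finally, $\mu$ and the elements of $c_0+B+B$ are
images of monomials of degree at most $3$. The folding is admissible, and
Proposition~\ref{prop: criterion} applies.

For the last statement, a very ample line bundle separates $1$-jets, so
products of $d\ge4$ of its sections separate $4$-jets.
\end{proof}

\subsection{Cubic sections}

Here we use the diagonal initial terms of minors, which underlie the
classical toric degeneration of the Grassmannian
\cite[Chapter~11]{Sturmfels}.

\begin{prop}\label{prop: cubics}
If $2\le k\le n-2$, then a very general cubic section of $\Gr(k,n)$ has
even torsion order.
\end{prop}

\begin{proof}
Let $m=n-k$. We work at the origin of the chart of $k\times m$ matrices
$Z=(z_{ab})$, where the Pl\"ucker coordinates are, up to sign, the minors
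of $Z$ of all sizes. Give $z_{ab}$ the weight $a(m+1-b)$. By the
rearrangement inequality, the initial form of each minor is the product of
its diagonal entries.

Partition the entries of $Z$ by the value of $b-a$ into the diagonals
$\delta_0,\dots,\delta_{n-2}$. We have $\delta_0=\{z_{k1}\}$ and
$\delta_{n-2}=\{z_{1m}\}$, and every other diagonal has at least two
entries. Let $\Delta_j$ be the product of the entries of $\delta_j$. Then
$A(\mathcal O(1))$ contains $1$, every variable and every $\Delta_j$.

Put $\gamma_0=1$, and for $1\le j\le n-3$ let $\gamma_j$ be any entry of
$\delta_j$. By \eqref{eq: minkowski}, the triples
\[
\gamma_j\cdot(1,\ \Delta_j,\ \Delta_j^2),\qquad 0\le j\le n-3,
\]
form a folding of $A(\mathcal O(3))$ with directions $\Delta_j$. Its
quotient lattice is
\[
\ZZ e\oplus\bigoplus_{j=1}^{n-3}\ZZ^{\delta_j}/\ZZ(1,\dots,1),
\qquad e=\pi(z_{1m}).
\]
For $j\ge1$, the vector $\pi(\gamma_j)$ lies in the $j$th summand and is
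non-zero modulo $2$. So the parities are distinct and differ from $e$.
The images of the entries of $\delta_j$ span the $j$th summand and add up
to zero. Therefore $\conv(B)$ is again a full-dimensional pyramid with apex
$e$, whose base contains $0$ in its relative interior. As in the previous
proof, the choice $c_0=e$ and $\mu=2e$ shows that the folding is
admissible.
\end{proof}

\subsection{Quadric sections}

In degree two there is no spare factor to carry the parity. We use a
different weight, for which every variable can be multiplied by many
others inside a single minor.

\begin{setup}\label{setup: flags}
Let $Y=\Fl(K;n)$ and fix $k\in K$ with $k\ge3$. Suppose that
$R=\lfloor(n-k)/6\rfloor$ is at least $3$. We work at the origin of the
chart of block upper unitriangular $n\times n$ matrices. Its coordinates
are the entries $z_{ab}$ with $a\le l<b$ for some $l\in K$. For $l\in K$,
let $\ML_l$ be the line bundle whose sections are spanned by the maximal
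minors of the first $l$ rows.

Index the first three rows by $\ZZ/3$. Choose $6R$ of the last $n-k$
columns and \emph{mark} one entry in each, so that each of the first three
rows has $2R$ marked entries. We name the marked entries of row $i$
\[
x_{i,1},\dots,x_{i,R},\qquad p_{i-1,1},\dots,p_{i-1,R}.
\]
Marked variables have weight $2$, and all other variables have weight $3$.
A \emph{transversal} is a product of marked variables from distinct rows,
possibly empty. If $z_{ab}$ is unmarked and $a\le k<b$, then a row
$i\in\ZZ/3$ is \emph{free} for $z_{ab}$ if it is not row $a$ and has no
marked entry in column $b$. For the other unmarked variables, all three
rows are free.
\end{setup}

\begin{lemma}\label{lem: monomials}
Assume Setup~\ref{setup: flags}, and let
$\ML=\bigotimes_{l\in K}\ML_l^{d_l}$ with all $d_l\ge2$. Then $A(\ML)$ contains:
\begin{enumerate}
\item[(1)] all products of two transversals, and all monomials of degree
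at most two;
\item[(2)] the monomials $\gamma$, $\gamma z$ and $\gamma z^2$, where $z$
is unmarked and $\gamma$ is a product of marked variables from rows that
are free for $z$, with at most two from each row.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the first $l$ rows as $(T\mid Z)$, where $T$ is an $l\times l$
unitriangular matrix. Up to sign, their maximal minors are the minors of
$T^{-1}Z$. So for each $i\times i$ minor of $Z$, there is a section of
$\ML_l$ equal to that minor plus terms of degree greater than $i$. These
extra terms have weight at least $2i+2$. In particular, $A(\ML_l)$
contains $1$ and every $z_{ab}$ with $a\le l<b$.

Now take $l=k$. A transversal of degree $i$ is a term of weight $2i$ in a
minor of $Z$. Each column has at most one marked entry, so all other terms
of this minor are heavier. Hence $A(\ML_k)$ contains every transversal,
and (1) follows from \eqref{eq: minkowski}.

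Next, let $z=z_{ab}$ be unmarked with $a\le k<b$, and let $\tau$ be a
transversal of degree $i-1$ in rows that are free for $z$. Then $\tau z$
is a term of weight $2i+1$ in a minor of $Z$. Column $b$ has no marked
entry in this minor. So every other term has an unmarked factor in column
$b$ and another in one of the columns of $\tau$, and its weight is at
least $2i+2$. Thus $\tau z\in A(\ML_k)$. Since $\gamma$ is a product of
two such transversals, (2) holds for $z$. For any other unmarked variable
$z$, we have $\gamma\in A(\ML_k^2)$ and $1,z,z^2\in A(\ML_l^2)$ for some
$l\ne k$. We conclude by \eqref{eq: minkowski}.
\end{proof}

Consider a set with $R$ elements of each of three types. The number of its
subsets of size three or four with at most two elements of each type is
\[
\eta(R)=R^3+6R\binom R2+3\binom R2^2+3R^2\binom R2 .
\]

\begin{prop}\label{prop: quadrics}
Assume Setup~\ref{setup: flags} and suppose that $\dim Y\le\eta(R)$. Then
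a very general hypersurface in $Y$ whose degrees are all at least $2$ has
even torsion order.
\end{prop}

\begin{proof}
As directions, we take the $3R$ products $x_{i,j}p_{i,j}$ and all unmarked
variables. Together with the $x_{i,j}$, they form a lattice basis. The
quotient lattice has a basis $(e_{i,j})$ such that $\pi(x_{i,j})=e_{i,j}$
and $\pi(p_{i,j})=-e_{i,j}$. We say that $e_{i,j}$ has \emph{type} $i$,
and we view parities as subsets of this basis. Notice that the marked
variables in row $i$ give all basis vectors of types $i$ and $i-1$.

For the direction $x_{i,j}p_{i,j}$, we use the triple
\[
x_{i-1,j}\cdot(1,\ x_{i,j}p_{i,j},\ x_{i,j}^2p_{i,j}^2).
\]
Its variables lie in rows $i-1$, $i$ and $i+1$, so the triple lies in
$A(\ML)$ by Lemma~\ref{lem: monomials}(1). These triples have distinct
parities of size one.

For an unmarked variable $z$, we use a triple $\gamma_z\cdot(1,z,z^2)$
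from Lemma~\ref{lem: monomials}(2). Every such $z$ has at least one free
row. We choose the monomials $\gamma_z$ by taking cases.

\begin{case}
Assume that row $i$ is the only free row for $z=z_{ab}$. Then column $b$
is marked in one of the other two rows, and $a$ is the remaining row. So
there are $4R$ such variables for each $i$. Products of two marked
variables from row $i$ give all parities $\{e_{i,j},e_{i,j'}\}$ with
$j\ne j'$, and all parities $\{e_{i,j},e_{i-1,j'}\}$. There are
$\binom R2+R^2\ge4R$ of these, and the lists for different $i$ are
disjoint. So we may give all variables in this case distinct parities of
size two.
\end{case}

\begin{case}
Assume that $z$ has two free rows, which we may write as $i$ and $i+1$.
Let $S$ be any of the $\eta(R)$ subsets counted above. We take its
elements of type $i-1$ from row $i$, and those of type $i+1$ from row
$i+1$. Since $|S|\le4$, its elements of type $i$ can then be shared
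between the two rows so that each row is used at most twice. Hence $S$ is
an available parity for $z$. There are at most $\dim Y\le\eta(R)$
variables in this case, so we may give them distinct parities of size
three or four.
\end{case}

All parities are now distinct and non-zero. Let $c_0=0$ and $\mu=e_{1,1}$,
which is the parity of one of the triples. Since $\conv(B)$ is the
cross-polytope with vertices $\pm e_{i,j}$, the point $\mu$ lies in the
interior of $2\conv(B)$. By Lemma~\ref{lem: monomials}(1), the set
$\pi(A(\ML))$ contains $\mu$ and $B+B$. So the folding is admissible, and
we apply Proposition~\ref{prop: criterion}.
\end{proof}

We can now prove the first two theorems. Observe that the quantity
\[
\frac{\eta(R)}{R^2}=R+3(R-1)+\tfrac34(R-1)^2+\tfrac32R(R-1)
\]
increases with $R$, while $(6R+5)^2/R^2$ decreases. We have
$\eta(5)=1475\ge35^2$ and $\eta(7)=5635\ge2\cdot47^2$. Since
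$n-k\le6R+5$, it follows that
\begin{equation}\label{eq: eta}
\eta(R)\ge(n-k)^2\ \text{ if }n-k\ge30,\qquad
\eta(R)\ge2(n-k)^2\ \text{ if }n-k\ge42 .
\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{thm: grassmannians}]
If $d\ge4$, we apply Theorem~\ref{thm: jets}. If $d=3$, then $k\ge2$ and
we apply Proposition~\ref{prop: cubics}. If $d=2$, then $k\ge3$ and
$\dim\Gr(k,n)\le(n-k)^2$. So the result follows from \eqref{eq: eta} and
Proposition~\ref{prop: quadrics}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm: flags}]
Suppose first that all degrees are at least $2$. After passing to dual
flags if necessary, we have $3\le k\le n-k$. Then $n-k\ge42$ and
$\dim\Fl(K;n)\le n^2/2\le2(n-k)^2$. We conclude by \eqref{eq: eta} and
Proposition~\ref{prop: quadrics}.

Suppose now that $d_l=1$ for some $l\in K$, and let $D=\dim\Fl(K;n)$. Each
block unitriangular matrix is obtained uniquely from one with
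$z_{l,l+1}=0$ by adding $y$ times row $l+1$ to row $l$. This identifies
the chart with $\BA^{D-1}\times\BA^1$. The maximal minors of the first
$l'$ rows do not depend on $y$ if $l'\ne l$, and they have degree at most
one in $y$ if $l'=l$. So $X$ has an equation $\alpha y+\beta=0$, where
$\alpha$ and $\beta$ are polynomials on $\BA^{D-1}$. For general $X$, we
have $\alpha\ne0$ and $X$ is irreducible. Hence $X$ is birational to
$\BA^{D-1}$.
\end{proof}

\begin{remark}\label{rmk: remaining}
Hyperplane sections of Grassmannians and smooth quadrics in projective
space are rational. So, in dimension at least two,
Theorem~\ref{thm: grassmannians} decides stable rationality for very
general hypersurfaces in all Grassmannians, apart from:
\begin{itemize}
\item cubic hypersurfaces in projective space;
\item quadric sections of $\Gr(2,n)$;
\item quadric sections of the finitely many $\Gr(k,n)$ with
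$3\le k\le n-k\le29$.
\end{itemize}
We prove nothing about the first two families. Both have rational members,
namely cubic surfaces and quadric sections of $\Gr(2,4)$. We have not
optimized the bound in the third. For instance, $\eta(3)=189$ and
$\eta(4)=604$, so Proposition~\ref{prop: quadrics} already covers quadric
sections of $\Gr(3,n)$ for all $n\ge21$.
\end{remark}

\end{document}
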